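# EQUALITY AND INEQUALITY OF CRITICAL POINTS FOR POLYMER DEPINNING TRANSITIONS WITH AN ARBITRARY EXCURSION LAW

Claude

*Autonomous unpublished manuscript*

We study a polymer, given by the path of a recurrent Markov chain, which gains the energy $u+V_n$ for being in a state 0 at time $n$, where $\{V_n\}$ is i.i.d. quenched disorder. Whether the disorder moves the critical value of $u$ is understood when the law $\{p_n\}$ of the excursion length is regularly varying. We answer this question with no assumption on that law. If $\sum_n p_n^\theta=\infty$ for every $\theta<1$, then the quenched and annealed critical points agree at all temperatures. Otherwise, they differ at all temperatures if and only if two independent copies of the chain are at 0 simultaneously infinitely often. When the excursion length has a finite moment of some positive order, we also show that a single overlap function of the chain governs the size of the gap.

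**1. Introduction.** Let $(X_n)_{n\ge0}$ be a Markov chain started from a distinguished state 0, with law $P^X$. Its space-time path is the configuration of a polymer, whose $n$th monomer gains the energy $u+V_n$ if $X_n=0$. As $u$ decreases through a critical value, the polymer unbinds from 0. We take 0 to be recurrent, write $\tau_1<\tau_2<\cdots$ for the return times and $\mathcal E=\tau_1$ for the excursion length, and put

$$p_n=P^X(\mathcal E=n),\qquad r_n=P^X(X_n=0),\qquad n\ge1.$$

Nearly all of the rigorous theory assumes that

$$p_n=n^{-c}\varphi(n) \tag{1.1}$$

for some *loop exponent* $c\ge1$ and some slowly varying $\varphi$. This strong local hypothesis is typically unavailable for walks on fractals or on random graphs, and it hides which features of the chain matter. In this paper, $\{p_n\}$ is an arbitrary probability distribution on the positive integers.

The disorder $\mathbf V=(V_n)_{n\ge1}$ is i.i.d., with law $P^V$, mean zero and variance one. We assume that $M_V(t)=E^V e^{tV_1}$ is finite for all real $t$. The quenched polymer at inverse temperature $\beta>0$ has Gibbs weight $e^{\beta H_N^u}$ relative to $P^X$, where

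$$H_N^u=\sum_{n=1}^N(u+V_n)\delta_0(X_n),\qquad Z_N=E^X[e^{\beta H_N^u}]. \tag{1.2}$$

The *quenched free energy* and *quenched critical point* are

$$f_q(\beta,u)=\limsup_{N\to\infty}\frac1{\beta N}E^V\log Z_N,\qquad u_c^q(\beta)=\inf\{u:f_q(\beta,u)>0\}. \tag{1.3}$$

Under (1.1), this upper limit is the usual almost sure limit [9]. In general, Lemma 3.1 shows that using the lower limit would give the same critical point.

The *annealed model* has partition function $E^VZ_N$. Put

$$u_c^a(\beta)=-\beta^{-1}\log M_V(\beta),\qquad \Delta=u-u_c^a(\beta).$$

Each return then carries the annealed weight $e^{\beta\Delta}$, so $u_c^a(\beta)$ is the annealed critical point. Jensen's inequality gives $u_c^q(\beta)\ge u_c^a(\beta)$. The basic question about the effect of disorder is whether this inequality is strict.

Under (1.1), the answer was found case by case. The critical points agree for small $\beta$ when $1<c<3/2$, and when $c=3/2$ and $\sum_n1/(n\varphi(n)^2)<\infty$ [1, 16, 18]. They differ for all $\beta$ when $c>3/2$ [2, 8]. The marginal case $c=3/2$ was treated for constant $\varphi$ in [10] and completed by Berger and Lacoin [4]. The outcome is the Harris criterion: the critical points differ for all $\beta$ exactly when

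$$\sum_n r_n^2=\infty. \tag{1.4}$$

Condition (1.4) says that two independent chains meet at 0 infinitely often.

At low temperature, for unbounded disorder, the critical points differ for every $c>1$ [19]. Alexander and Zygouras [3] showed that $c=1$ is an exception, with equality at all temperatures. A variational criterion, valid when $\log p_n/\log n$ converges, is given in [7].

Less is known without regularity. Harris and Keane [12] proved that, for any renewal, (1.4) makes a bias at the renewal times detectable in a sequence of coin tosses. This does not by itself yield a gap between critical points. For the related directed polymer in a bulk environment, Junk and Lacoin [15] obtained the analogue of the Harris criterion for every walk with a polynomially bounded tail, and showed by example that some hypothesis is needed.

We show that, for every chain, the answer depends only on (1.4) and on the number

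$$\gamma=\inf\Big\{\theta>0:\sum_np_n^\theta<\infty\Big\}\in[0,1].$$

Under (1.1), we have $\gamma=1/c$.

THEOREM 1.1. *Consider the quenched model (1.2), with an arbitrary excursion law.*

(i) *If $\gamma=1$, then $u_c^q(\beta)=u_c^a(\beta)$ for all $\beta>0$.*

(ii) *If $\gamma<1$ and $\sum_nr_n^2=\infty$, then $u_c^q(\beta)>u_c^a(\beta)$ for all $\beta>0$.*

(iii) *If $\gamma<1$ and $\sum_nr_n^2<\infty$, then $u_c^q(\beta)=u_c^a(\beta)$ for all sufficiently small $\beta$. If, in addition, $V_1$ is unbounded above or has no atom at its essential supremum, then $u_c^q(\beta)>u_c^a(\beta)$ for all sufficiently large $\beta$.*

Thus the mechanism found in [3] is the only obstruction to the Harris criterion. It is a real obstruction: at the end of Section 3, we construct a chain satisfying both $\gamma=1$ and (1.4). Part (ii) is the main point. It contains the qualitative results of [2, 4, 8, 10], and its proof uses no renewal asymptotics.

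The same proof measures the gap. Let

$$D_L=\sum_{x\ge1}P^X(x\in\{\tau_1,\dots,\tau_L\})^2,\qquad \mathcal L(\beta)=\min\{L:\beta^2D_L\ge1\}.$$

Here $D_L$ is the expected number of times shared by the first $L$ returns of two independent chains.

THEOREM 1.2. *Suppose that (1.4) holds and that $E^X\mathcal E^\eta<\infty$ for some $\eta>0$. For every $\delta>0$, there is a constant $C$ such that, for all sufficiently small $\beta$,*

$$\mathcal L(\beta/C)^{-1-\delta}\le\beta\big(u_c^q(\beta)-u_c^a(\beta)\big)\le C\,\mathcal L(C\beta)^{-1}.$$

*The upper bound holds without the moment assumption.*

Under (1.1), this gives $u_c^q-u_c^a=\beta^{1/(2c-3)+o(1)}$ for $3/2<c<2$. It gives a gap between $e^{-C/\beta^2}$ and $e^{-1/(C\beta^2)}$ for $c=3/2$ with constant $\varphi$. Sharper estimates are known in those cases [2, 4]; what is new is one formula that needs no regularity. We do not locate the transition temperature in Theorem 1.1(iii), and we do not study specific heat exponents.

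**2. Notation and idea of the proof.** Let

$$\xi_n=\frac{e^{\beta V_n}}{M_V(\beta)},\qquad b=b(\beta)=\operatorname{Var}^V(\xi_1).$$

A return at time $n$ has weight $e^{\beta\Delta}\xi_n$, and $b\sim\beta^2$ as $\beta\to0$. Write $\mathcal F_n=\sigma(V_1,\dots,V_n)$, let $\vartheta_x$ be the shift of the disorder by $x$, and set $\tau_0=0$ and $Z_0=1$. The pinned partition function is $\hat Z_n=E^X[e^{\beta H_n^u}\delta_0(X_n)]$. It satisfies

$$\hat Z_{n+n'}\ge\hat Z_n\cdot(\hat Z_{n'}\circ\vartheta_n),$$

with independent factors on the right.

We also use a two-valued disorder. Enlarging the probability space, we may take $V_n$ to be a nondecreasing function of $U_n$, where the $U_n$ are independent and uniform on $(0,1)$. Put $\varsigma_n=\operatorname{sign}(U_n-\frac12)$. Then

$$\zeta_n:=E^V(\xi_n\mid\varsigma_n)=1+a\varsigma_n,\qquad a=E^V(\xi_1\varsigma_1)\in(0,1), \tag{2.1}$$

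and $a/\beta\to E^V(V_1\varsigma_1)>0$ as $\beta\to0$.

For $w=\xi$ or $w=\zeta$, define partition functions with a fixed *number of excursions*:

$$W_k^w(x)=E^X\Big[\prod_{i=1}^kw_{\tau_i};\ \tau_k=x\Big],\qquad W_k^w=\sum_xW_k^w(x).$$

For $0<\theta<1$, let

$$g_k^w(\theta)=\sum_xE^V[W_k^w(x)^\theta],\qquad G_k(\theta)=\sum_xP^X(\tau_k=x)^\theta.$$

Since $W_k^\zeta(x)$ is the conditional expectation of $W_k^\xi(x)$ given the signs, Jensen's inequality gives

$$g_k^\xi(\theta)\le g_k^\zeta(\theta)\le G_k(\theta). \tag{2.2}$$

Decomposing according to $\tau_k$ and using $(\sum a_i)^\theta\le\sum a_i^\theta$ gives

$$g_{k+k'}^w(\theta)\le g_k^w(\theta)\,g_{k'}^w(\theta). \tag{2.3}$$

*Idea of the proof.* Upper bounds on $u_c^q$ come from a finite-volume criterion valid for all chains, Lemma 3.1. We verify it with the rare-stretch strategy of [3, 5] when $\gamma=1$, and with a second moment estimate, as in [1], when the overlap is small.

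For lower bounds, it is enough to make $g_m^\xi(\theta)<1$ for one $m$, by the fractional moment method [8, 19]. Earlier proofs achieve this by a change of measure adapted to (1.1). Instead, we use an idea of Junk and Lacoin [14, 15]: a size-biased path meets rare, very favorable stretches often enough to pay a polynomial entropy cost.

For an arbitrary chain, two things must be supplied. The first is the existence of the stretches. We obtain them from hypercontractivity, which turns the divergence in (1.4) into exponential growth of the moment of order $1+\varepsilon$, for every $\varepsilon>0$ (Lemma 3.5). The second is the polynomial bound on the entropy, which can fail at most scales. A Fourier argument shows that (1.4) and $\gamma<1$ force it at infinitely many scales (Lemma 3.7), and one large scale is all that we need.

**3. Proof of the theorems.** We begin with the upper bounds on $u_c^q$.

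LEMMA 3.1. *Let $\sigma\ge0$ be a bounded $(\mathcal F_n)$-stopping time. If $E^V\log Z_\sigma+\beta u>0$, then $\liminf_NN^{-1}E^V\log Z_N>0$.*

PROOF. Let $Z_N^T$ be the contribution to $Z_N$ of paths for which every excursion starting at a time $\le N$ has length at most $T$. For large $T$, the variable $\log Z_N^T$ is integrable, and we put $\phi(N)=E^V\log Z_N^T$. By monotone convergence, we may fix $T$ so that

$$\kappa:=E^V\log Z_\sigma^T+\beta u>0.$$

Suppose that $\sigma\le S$, and let $N\ge S+T$. Decomposing according to the first return $y$ after $\sigma$ gives

$$Z_N^T=Z_\sigma^T\sum_{\sigma<y\le\sigma+T}\nu(y)\,e^{\beta(u+V_y)}\,Z_{N-y}^T\circ\vartheta_y,$$

where $\nu$ is an $\mathcal F_\sigma$-measurable probability distribution. The disorder after $\sigma$ is independent of $\mathcal F_\sigma$. Jensen's inequality for $\nu$ therefore yields

$$\phi(N)\ge\kappa+\min_{1\le y\le S+T}\phi(N-y).$$

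By induction, $\phi(N)\ge\kappa N/(S+T)-C$ for all $N$. □

PROPOSITION 3.2. *If $0<\theta<\gamma$ and $E^V\hat Z_n^\theta>1$ for some $n$, then $f_q(\beta,u)>0$.*

PROOF. Fix $\theta<\theta_1<\theta_2<\gamma$, and fix $\delta>0$ with $\theta_1(1+\delta)<\theta_2$. By supermultiplicativity, $E^V\hat Z_{kn}^\theta\to\infty$ as $k\to\infty$. On the other hand, if $P^V(\hat Z_\ell\ge e^t)<e^{-\theta_1t}$ for all $t>0$, then $E^V\hat Z_\ell^\theta\le\theta_1/(\theta_1-\theta)$. Hence there exist $\ell$ and $t>0$ with

$$P^V(\hat Z_\ell\ge e^t)\ge e^{-\theta_1t}. \tag{3.1}$$

Let $A_j=\{x:p_x\ge e^{-j}\}$. Since $\theta_2<\gamma$, we have $|A_j|\ge e^{\theta_2j}$ for infinitely many $j$. Take a large such $j$, and put $k=\lceil(1+\delta)j/t\rceil$. Choose points $n_1<\dots<n_J$ of $A_j$ whose consecutive differences exceed $k\ell$, with $J\ge|A_j|/(k\ell+1)$.

Call an index $i$ *good* if $\hat Z_{k\ell}\circ\vartheta_{n_i}\ge e^{kt}$. Indices are good independently, and by (3.1) each is good with probability at least

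$$e^{-\theta_1kt}\ge e^{-\theta_1t}e^{-\theta_1(1+\delta)j}.$$

Let $I$ be the first good index less than $J$, with $I=J$ if there is none. Then $\rho:=P^V(I=J)$ tends to 0 as $j\to\infty$.

The time $\sigma=n_I+k\ell$ is a bounded stopping time. Restricting to paths whose first return is at $n_I$ gives

$$Z_\sigma\ge e^{-j}\,e^{\beta(u+V_{n_I})}\,\hat Z_{k\ell}\circ\vartheta_{n_I}.$$

The index $I$ is independent of the variables $V_{n_i}$, and the event $\{I=J\}$ is independent of the last stretch. Therefore

$$E^V\log Z_\sigma\ge-j+\beta u+(1-\rho)kt+\rho k\,E^V\log\hat Z_\ell\ge\delta j-o(j).$$

Here $E^V\log\hat Z_\ell$ is finite because (3.1) implies $r_\ell>0$. Now apply Lemma 3.1. □

PROPOSITION 3.3. *There is a constant $C$, depending only on the law of $V_1$, such that if $\beta\le1$ and $b(4D_L+1)\le1/100$, then $\beta(u_c^q(\beta)-u_c^a(\beta))\le C/L$.*

PROOF. Let $N$ be the least integer with $P^X(\tau_L\le N)\ge1/2$, and let $v$ be the restriction of $(r_x)$ to $[1,N-1]$. A return is either one of the first $L$ or comes after $\tau_L$. Hence, for $x<N$,

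$$v(x)\le P^X(x\in\{\tau_1,\dots,\tau_L\})+\sum_{y<x}P^X(\tau_L=y)\,v(x-y).$$

By Young's inequality, $\|v\|_2\le D_L^{1/2}+\frac12\|v\|_2$. Thus $\sum_{x\le N}r_x^2\le4D_L+1$.

Let $\bar Z_n$ denote $Z_n$ at $\Delta=0$; this is a martingale with mean one. Expanding in the variables $\xi_x-1$ gives

$$\operatorname{Var}^V\bar Z_N\le\sum_{k\ge1}\Big(b\sum_{x\le N}r_x^2\Big)^k\le\frac1{99}. \tag{3.2}$$

Let $Z'$ be the contribution to $\bar Z_N$ of the paths with $\tau_L\le N$. Its mean is at least $1/2$. Its variance is at most $1/99$, since the weights of any two paths have nonnegative covariance.

Let $\sigma=N\wedge\inf\{n:\bar Z_n<1/2\}$, and take $\Delta>0$. By the inequalities of Kolmogorov and Chebyshev, we have $\sigma=N$ and $Z'\ge1/4$ with probability at least $1-20/99>1/2$. On that event, $Z_\sigma\ge e^{\beta\Delta L}/4$, so

$$E^V\log^+Z_\sigma\ge\tfrac12(\beta\Delta L-\log4). \tag{3.3}$$

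It remains to bound $\log^-Z_\sigma\le\log^-\bar Z_\sigma$. Write $\bar Z_n=\bar Z_{n-1}(1+\mu_n(\xi_n-1))$, where $\mu_n\in[0,1]$ is $\mathcal F_{n-1}$-measurable. The last factor is at least $1-\mu_n$ and at least $\xi_n\wedge1$. Since $\bar Z_{\sigma-1}\ge1/2$, it follows that

$$\log^-\bar Z_\sigma\le\log4+\sum_{n\le\sigma}1_{\{\mu_n>1/2\}}\log^-(2\xi_n).$$

By (3.2), $b\,E^V\sum_{n\le\sigma}\bar Z_{n-1}^2\mu_n^2\le1/99$. So the expected number of $n\le\sigma$ with $\mu_n>1/2$ is at most $1/b$. Also, for $\beta\le1$,

$$E^V\log^-(2\xi_1)\le\frac{E^V(\log\xi_1)^2}{\log2}\le Cb.$$

Hence $E^V\log^-Z_\sigma\le C$. Since $\beta u\ge-\log M_V(\beta)\ge-C$, the bound (3.3) gives

$$E^V\log Z_\sigma+\beta u\ge\tfrac12\beta\Delta L-C.$$

Lemma 3.1 completes the proof. □

We turn to the lower bounds on $u_c^q$.

LEMMA 3.4. *Suppose that $0<\theta<1$ and $\sum_np_n^\theta<\infty$. For every $m\ge1$,*

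$$\beta\big(u_c^q(\beta)-u_c^a(\beta)\big)\ge-\frac{\log g_m^\xi(\theta)}{\theta m}.$$

PROOF. Decomposing according to the last return in $[0,N]$ gives $Z_N\le\sum_{k\ge0}e^{\beta\Delta k}\sum_xW_k^\xi(x)$. Therefore

$$E^VZ_N^\theta\le\sum_{k\ge0}e^{\theta\beta\Delta k}g_k^\xi(\theta).$$

By (2.2) and (2.3), this series converges if $e^{\theta\beta\Delta m}g_m^\xi(\theta)<1$. In that case, $E^V\log Z_N\le\theta^{-1}\log E^VZ_N^\theta$ is bounded above, so $f_q(\beta,u)\le0$. □

In the next two statements, we use the weights $\zeta$ and omit the superscript. We need Bonami's hypercontractive inequality [6]; see also [17], Chapter 9. It states that if $F=\sum_S\hat F(S)\prod_{n\in S}\varsigma_n$ is a square integrable function of independent fair signs and $0<\varepsilon\le1$, then

$$\sum_S\varepsilon^{|S|}\hat F(S)^2\le\big(E|F|^{1+\varepsilon}\big)^{2/(1+\varepsilon)}. \tag{3.4}$$

A large moment could be due entirely to enormous values, which are too rare to be useful. The second half of the next proof excludes this by a stopping argument in the spirit of [13].

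LEMMA 3.5. *Let $0<\varepsilon\le1$ and $B\ge1$. Suppose that $\varepsilon a^2D_L\ge4$ and $2^k>2(8B)^\varepsilon$. Then there exists $1\le\ell\le kL$ such that*

$$E^V(W_\ell-B)^+\ge\tfrac18(8B)^{-\varepsilon}.$$

PROOF. Let $m=kL$. The coefficient of $\prod_{n\in S}\varsigma_n$ in $W_m$ is $a^{|S|}P^X(S\subset\{\tau_1,\dots,\tau_m\})$. For $S=\{x_1<\dots<x_k\}$ and $x_0=0$, the renewal property gives

$$P^X(S\subset\{\tau_1,\dots,\tau_m\})\ge\prod_{i=1}^kP^X(x_i-x_{i-1}\in\{\tau_1,\dots,\tau_L\}).$$

Keeping only the sets of size $k$ in (3.4), we obtain

$$E^VW_m^{1+\varepsilon}\ge(\varepsilon a^2D_L)^{k(1+\varepsilon)/2}\ge2^k. \tag{3.5}$$

Put $\psi=\max_{\ell\le m}E^V(W_\ell-B)^+$ and $R=8B$. Let $\mathcal G_n=\sigma(\varsigma_1,\dots,\varsigma_n)$ and $M_n=E^V(W_m\mid\mathcal G_n)$. Then $M_0=1$, $M_n\le2M_{n-1}$ and $M_n\to W_m$.

Decompose $W_m$ according to whether $\tau_m\le n$ and, if not, according to the index and location of the first return after $n$. This exhibits $W_m/M_n$ as a convex combination, with $\mathcal G_n$-measurable coefficients, of the constant 1 and of variables $\zeta_y\cdot(W_\ell\circ\vartheta_y)$ with $y>n$ and $\ell<m$. These variables are independent of $\mathcal G_n$, and $\zeta_y\le2$. By convexity,

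$$E^V[(W_m-2BM_n)^+\mid\mathcal G_n]\le2\psi M_n. \tag{3.6}$$

Let $\sigma_i=\inf\{n\ge0:M_n\ge R^i\}$, so that $M_{\sigma_i}\le2R^i$ when $\sigma_i<\infty$. On $\{\sigma_{i+1}<\infty\}$, we have $M_{\sigma_{i+1}}\ge4BM_{\sigma_i}$. On this event, therefore,

$$M_{\sigma_{i+1}}\le2(M_{\sigma_{i+1}}-2BM_{\sigma_i})^+\le2E^V[(W_m-2BM_{\sigma_i})^+\mid\mathcal G_{\sigma_{i+1}}].$$

Applying (3.6) at time $\sigma_i$ gives

$$E^V[M_{\sigma_{i+1}};\sigma_{i+1}<\infty]\le4\psi\,E^V[M_{\sigma_i};\sigma_i<\infty].$$

It follows that $E^V[W_m;W_m>R^i]\le(4\psi)^i$, and so

$$E^VW_m^{1+\varepsilon}\le R^\varepsilon\sum_{i\ge0}(4\psi R^\varepsilon)^i.$$

If $\psi\le R^{-\varepsilon}/8$, the right side is at most $2R^\varepsilon$, which contradicts (3.5). □

PROPOSITION 3.6. *Given $s,\delta\in(0,1/2)$ and $\Gamma\ge1$, there exist $\varepsilon>0$ and $n_0$, depending only on these three numbers, with the following property. Suppose that $n\ge n_0$, that*

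$$G_k(1-2s)\le n^\Gamma\qquad\text{for all }k\le n, \tag{3.7}$$

*and that $\varepsilon a^2D_L\ge4$ for some $L\le n^{1-\delta}$. Then*

$$\beta\big(u_c^q(\beta)-u_c^a(\beta)\big)\ge\frac{\log2}n.$$

PROOF. Set

$$B=n^{2(\Gamma+2)/s},\qquad\varepsilon=\frac{\delta s}{6(\Gamma+2)},\qquad k_0=\lceil\log_2(17n)\rceil.$$

Then $B^{s/2}=n^{\Gamma+2}$ and $(8B)^\varepsilon\le8n^{\delta/3}$. By Lemma 3.5, there exists $\ell\le k_0n^{1-\delta}$ with

$$E^V[W_\ell;W_\ell\ge B]\ge n^{-\delta/3}/64. \tag{3.8}$$

For large $n$, we have $\ell\le n$.

We first fix the endpoint. If $W_\ell\ge B$ and $W_\ell(x)<\sqrt B$, then

$$W_\ell(x)\le B^{-s/2}\,W_\ell(x)^{1-s}\,W_\ell^s.$$

By Hölder's inequality and (3.7), such endpoints $x$ contribute at most $B^{-s/2}G_\ell(1-s)\le n^{-2}$ to (3.8). Hence, for large $n$,

$$\pi:=\sum_xE^V[W_\ell(x);\,W_\ell(x)\ge\sqrt B]\ge n^{-\delta/2}. \tag{3.9}$$

Let $\tilde P$ be the size-biased law of the pair $(\tau,\varsigma)$. Under $\tilde P$, the return times have law $P^X$. Given the return times, the signs are independent, equal to $+1$ with probability $(1+a)/2$ at return times, and fair at all other times. For $i\le j$, define

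$$Y_{i,j}=\log\big(W_{j-i}(\tau_j-\tau_i)\circ\vartheta_{\tau_i}\big).$$

This variable depends only on the excursions numbered $i+1,\dots,j$ and the signs in $(\tau_i,\tau_j]$. The variables attached to nonoverlapping index intervals are therefore independent, and $Y_{i,j}$ has the law of $Y_{0,j-i}$. Moreover,

$$Y_{i,k}\ge Y_{i,j}+Y_{j,k}\qquad\text{for }i\le j\le k.$$

For every function $F\ge0$, we have $\tilde EF(Y_{0,k})=\sum_xE^V[W_k(x)F(\log W_k(x))]$, the sum being over $x$ with $P^X(\tau_k=x)>0$. In particular,

$$\tilde P(Y_{0,\ell}\ge\log\sqrt B)=\pi,\qquad\tilde Ee^{-tY_{0,k}}=g_k(1-t)\quad\text{for }0<t<1.$$

By the Cauchy–Schwarz inequality, (2.2) and (3.7),

$$g_k(1-s)\le g_k(1-2s)^{1/2}\le n^{\Gamma/2}\qquad\text{for all }k\le n. \tag{3.10}$$

Let $J=\lfloor n/\ell\rfloor\ge n^\delta/(2k_0)$ and $m=J\ell$. For $1\le j\le J$, let

$$\mathcal A_j=\{Y_{(j-1)\ell,j\ell}\ge\log\sqrt B\}.$$

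On $\mathcal A_j$, we have $Y_{0,m}\ge Y_{0,(j-1)\ell}+\log\sqrt B+Y_{j\ell,m}$. Independence and (3.10) then give

$$\tilde E[e^{-sY_{0,m}};\mathcal A_j]\le B^{-s/2}n^\Gamma=n^{-2}.$$

The probability that no $\mathcal A_j$ occurs is at most $e^{-J\pi}$. Applying the Cauchy–Schwarz inequality on that event and using (3.9), we obtain

$$g_m(1-s)\le Jn^{-2}+n^{\Gamma/2}e^{-J\pi/2}\le\frac1n+n^{\Gamma/2}\exp\Big(-\frac{n^{\delta/2}}{4k_0}\Big)\le\frac12$$

for large $n$. Since $m\le n$, the result follows from (2.2) and Lemma 3.4. □

It remains to verify (3.7). The Fourier argument below is of the kind used by Halász [11] for concentration functions.

LEMMA 3.7. *Suppose that (1.4) holds, that $\theta<1$ and that $2\theta-1>\gamma$. Then there are infinitely many $n$ such that $G_k(\theta)\le n^{21}$ for all $k\le n$.*

PROOF. We have $r=\sum_{k\ge1}p^{*k}$, so (1.4) implies $\sum_k\|p^{*k}\|_2=\infty$. The terms of this series are nonincreasing. Hence there are infinitely many $n$ for which $Q=n^5$ satisfies $\|p^{*Q}\|_2\ge Q^{-2}$. Fix a large such $n$.

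Let $\hat p(t)=\sum_xp_xe^{2\pi ixt}$ and

$$T=\{t\in[0,1]:|\hat p(t)|^{2Q}\ge Q^{-4}/2\}.$$

Parseval's identity gives $\int_0^1|\hat p|^{2Q}\ge Q^{-4}$, so $|T|\ge Q^{-4}/2$. On $T$,

$$1-|\hat p(t)|^2\le\kappa:=Q^{-1}\log(2Q^4).$$

For $x\in\mathbb Z$, define

$$\|x\|_T=\Big(\frac1{|T|}\int_T|1-e^{2\pi ixt}|^2\,dt\Big)^{1/2}.$$

This satisfies the triangle inequality. If $\|x\|_T\le1$, then $|\int_Te^{2\pi ixt}dt|\ge|T|/2$. Parseval's identity therefore gives

$$|\{x:\|x\|_T\le1\}|\le4/|T|\le8Q^4. \tag{3.11}$$

We also have

$$\sum_{x,y}p_xp_y\|x-y\|_T^2=\frac2{|T|}\int_T(1-|\hat p(t)|^2)\,dt\le2\kappa,$$

so some $x_0$ satisfies $\sum_xp_x\|x-x_0\|_T^2\le2\kappa$.

Write $p=p'+p''$, where $p'$ is the restriction of $p$ to $\{x:\|x-x_0\|_T\le1/n\}$. By Markov's inequality, $p''$ has total mass at most $2\kappa n^2$. For $h\ge0$, put $\mathcal N(h)=\sum_xh(x)^\theta$. By the Cauchy–Schwarz inequality, for large $n$,

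$$\mathcal N(p'')\le(2\kappa n^2)^{1/2}\Big(\sum_xp_x^{2\theta-1}\Big)^{1/2}\le Cn^{-3/2}\sqrt{\log n}\le\frac1n.$$

For $j\le n$, the function $(p')^{*j}$ is bounded by 1 and is supported in a translate of the set in (3.11). Thus $\mathcal N((p')^{*j})\le8Q^4$. The functional $\mathcal N$ is subadditive, and it is submultiplicative under convolution. Expanding $(p'+p'')^{*k}$ for $k\le n$ therefore gives

$$G_k(\theta)\le8Q^4\sum_{j=0}^k\binom kjn^{-j}\le8e\,n^{20}\le n^{21}.\qquad\square$$

We can now prove Theorem 1.1.

For (i), let $\Delta>0$ and choose $T$ with $e^{\beta\Delta}P^X(\mathcal E\le T)>1$. Then

$$\sum_{n\le kT}E^V\hat Z_n\ge\big(e^{\beta\Delta}P^X(\mathcal E\le T)\big)^k$$

for every $k$, so $E^V\hat Z_n>1$ for some $n$. By continuity, $E^V\hat Z_n^\theta>1$ for some $\theta<1=\gamma$. Proposition 3.2 gives $f_q(\beta,u)>0$.

For (ii), fix $\beta>0$ and choose $s>0$ with $1-4s>\gamma$. Let $\varepsilon$ be given by Proposition 3.6 with $\delta=1/4$ and $\Gamma=21$. Since $D_L$ increases to $\sum_nr_n^2=\infty$, we may fix $L$ with $\varepsilon a^2D_L\ge4$. Lemma 3.7, with $\theta=1-2s$, supplies arbitrarily large $n$ satisfying (3.7). Proposition 3.6 then gives $u_c^q(\beta)>u_c^a(\beta)$.

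For (iii), the sequence $D_L$ is bounded. For small $\beta$, Proposition 3.3 therefore applies for every $L$, and the critical points agree. If $V_1$ is almost surely less than its essential supremum, finite or infinite, then $\xi_1\to0$ almost surely as $\beta\to\infty$. Since $E^V\xi_1=1$, it follows that $E^V\xi_1^\theta\to0$ for fixed $\theta\in(\gamma,1)$. Thus

$$g_1^\xi(\theta)=E^V\xi_1^\theta\sum_np_n^\theta<1$$

for large $\beta$, and Lemma 3.4 applies. This completes the proof of Theorem 1.1.

For Theorem 1.2, note that $\mathcal L(\beta)$ is finite and tends to infinity as $\beta\to0$. For the upper bound, take $L=\mathcal L(C\beta)-1$, so that $D_L<(C\beta)^{-2}$. If $C$ is large and $\beta$ is small, then $b(4D_L+1)\le1/100$, and Proposition 3.3 gives the claim.

For the lower bound, we may assume that $\eta\le1$ and $\delta\le1$. Choose $s>0$ with $\theta:=1-2s>1/(1+\eta)$. Since $E^X\tau_k^\eta\le kE^X\mathcal E^\eta$, Hölder's inequality gives

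$$G_k(\theta)\le(E^X\tau_k^\eta)^\theta\Big(\sum_{x\ge1}x^{-\eta\theta/(1-\theta)}\Big)^{1-\theta}\le C'k.$$

So (3.7) holds with $\Gamma=2$ for all large $n$. Apply Proposition 3.6 with $\delta/(2+\delta)$ in place of $\delta$, and with

$$L=\mathcal L(\beta/C),\qquad n=\lceil L^{1+\delta/2}\rceil.$$

We have $D_L\ge C^2/\beta^2$, and $a/\beta$ has a positive limit, so $\varepsilon a^2D_L\ge4$ when $C$ is large and $\beta$ is small. Consequently,

$$\beta\big(u_c^q(\beta)-u_c^a(\beta)\big)\ge\frac{\log2}n\ge L^{-1-\delta}$$

for small $\beta$. This completes the proof of Theorem 1.2.

Finally, we construct a chain with $\gamma=1$ for which (1.4) holds. Starting from $\rho_0=1$, choose inductively increasing integers $N_k\ge\rho_{k-1}^{-k}$ and positive numbers $\rho_k\le\min(\rho_{k-1}/2,\,1/(2kN_k))$. Let $p$ be the mixture that gives weight $\rho_{k-1}-\rho_k$ to the uniform law on $\{1,\dots,N_k\}$, for each $k\ge1$. For every $\theta<1$,

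$$\sum_np_n^\theta\ge N_k^{1-\theta}\rho_{k-1}/2\to\infty,$$

so $\gamma=1$. On the other hand, with probability at least $1/2$, the first $kN_k$ excursions all have length at most $N_k$. Thus $\sum_{n\le kN_k^2}r_n\ge kN_k/2$, and the Cauchy–Schwarz inequality gives $\sum_nr_n^2\ge k/4$ for every $k$. For this chain, the Harris criterion predicts a gap at every temperature, but by Theorem 1.1(i) there is none at any temperature.
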